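\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Esc}{\mathrm{Esc}}

\title{On clusters of interacting Brownian loops in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fortuin--Kasteleyn clusters of the lattice $\varphi^4$ model are also the clusters of Symanzik's gas of interacting loops. We show that on the three-dimensional torus, for every coupling constant and every mass, the measures carried by these clusters have a scaling limit, jointly with the convergence of the field to the $\Phi^4_3$ field. Consequently, the $\Phi^4_3$ field is a sum of countably many positive measures with independent fair signs. Each of these measures has a connected support of dimension $5/2$.
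\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Euclidean field with a sign symmetry is usually described by its correlation functions. On the lattice, it can also be described geometrically: space is cut into random clusters, and a fair coin gives a sign to each of them. It is not at all clear that this picture survives in the continuum, where the field is no longer a function. In two dimensions, it does survive for the critical Ising model \cite{CCK} and for the Gaussian Free Field (GFF) \cite{ALS}, and the proofs rely on planar conformal invariance.

Werner \cite{W} asked what happens in higher dimensions. He considered the sign clusters of the GFF on the cable graph of $\Z^d$, which are the clusters of a Brownian loop-soup \cite{Lupu}, and conjectured that for $d=3,4,5$ they have a scaling limit of dimension $1+d/2$. He also recalled that loop representations were introduced by Symanzik \cite{Sy} (see also \cite{BFS,Dy}) in order to understand \emph{interacting} fields. Two developments form the background of the present paper:

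- Cai and Ding \cite{CD3} have proved Werner's conjecture on the scaling limit. The clusters of the free field converge as compact sets to a conformally invariant limit of the predicted dimension (for the dimension, see also \cite{DPR}). They point to the three-dimensional FK-Ising model as a further goal.

- The basic interacting field in three dimensions, the $\Phi^4_3$ field, can be studied through its Langevin dynamics, including on the lattice \cite{HM,ZZ,MW,GH}.

Our purpose is to construct the clusters of this interacting field. We prove (Theorem~\ref{main}) that the measures carried by the clusters of the lattice $\varphi^4$ model converge jointly with the field, and that in the limit
$$\Phi=\sum_{k\ge1}\sigma_k\nu_k .$$
Here $\Phi$ is the $\Phi^4_3$ field on the torus, the $\nu_k$ are positive measures with connected supports of dimension $5/2$, and the $\sigma_k$ are fair signs, independent of each other and of the $\nu_k$. No smallness of the coupling constant is needed. To our knowledge, this is the first scaling limit for the clusters of a non-Gaussian field in three dimensions. On large tori, spontaneous magnetization is then equivalent to the presence of a giant cluster (Corollary~\ref{giant}).

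One cannot deduce this from the free case by absolute continuity, because the $\Phi^4_3$ measure is singular with respect to the GFF \cite{BG}. (It follows that the law of $(\nu_k)$ is singular with respect to its free counterpart.) The exact formulas for connection probabilities are also lost. Furthermore, large clusters are fragile: already for the free field, they have of the order of $\dd^{-1/2}$ pivotal edges at mesh $\dd$ \cite{CD2}.

We view the clusters of $\Phi$ as level-set clusters of a GFF, above a continuous random level which depends on that GFF. The main danger is that this level could be an exceptional one, at which macroscopic clusters merge. We rule this out by perturbing the noise that drives the dynamics, in a way that raises the field everywhere and hardly changes its law. We also need the free clusters to converge on the torus, as measures, and jointly with the field. This is not the form of the theorem of \cite{CD3}, so we give a direct proof. It rests on an exact formula (Lemma~\ref{formula}): adding noise to the field at a vertex changes connection probabilities only if \emph{three} distinct clusters meet there.

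Several ideas are borrowed. Proving convergence by comparing two meshes goes back to Kozma \cite{Ko} and is also the strategy of \cite{CD3}. The invariance of two-point quantities under electrical equivalence is central in \cite{LW2}. Our ``hubs'' are an instance of Nummelin's splitting \cite{Nu}, and Lemma~\ref{hit} adapts an argument of Lawler \cite{La}. Shifts of the noise in singular equations are used in \cite{HMa}.

Section~\ref{Sback} collects the known facts that we use, and Section~\ref{Slimit} contains the precise statement. We treat the free field in Section~\ref{Sfree} and the interacting field in Section~\ref{Sint}.

\section{Background: cable graphs and the $\Phi^4_3$ model}\label{Sback}

\subsection{Networks}

A \emph{network} is a finite set with conductances $w_{xy}=w_{yx}\ge0$ (with $w_{xx}=0$) and killing rates $\kappa_x\ge0$. Put $w_x=\kappa_x+\sum_yw_{xy}$. The matrix with diagonal entries $w_x$ and off-diagonal entries $-w_{xy}$ is assumed to be invertible, and its inverse is the Green's function $G$. The random walk jumps from $x$ to $y$ with probability $w_{xy}/w_x$, and is killed with probability $\kappa_x/w_x$. Local times are normalized so that their means are given by $G$.

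The GFF $\phi$ has covariance $G$. It is extended to the cable graph by independent Brownian bridges of durations $1/w_{xy}$. An edge is \emph{open} if the field does not vanish on it. Given the values at the vertices, the edges are open independently, with probabilities
\begin{equation}\label{open}
1-\exp\bigl(-2w_{xy}(\phi_x\phi_y)_+\bigr).
\end{equation}
We write $C(x)$ for the sign cluster of $x$, $\sigma_C$ for the sign of a cluster $C$, and $x\lr y$ if $C(x)=C(y)$. We use the following standard facts (see \cite{Lupu,LW1,WP}).

(i) Given the open edges and $|\phi|$, the signs $\sigma_C$ are independent and fair. This remains true if the law of $\phi$ is reweighted by a function of $\phi^2$.

(ii) Given the clusters of some fixed vertices and the field on them, the field on the rest of the cable graph is a GFF with zero boundary conditions on these clusters.

(iii) [Dynkin's isomorphism] Let $\mu_{xy}$ be the measure of mass $G(x,y)$ on paths obtained by stopping the cable-graph Brownian motion started at $x$ according to its local time at $y$. Let $\ell_\gamma$ be the local time of a path $\gamma$. For $F\ge0$,
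$$E[\phi_x\phi_yF(\phi^2)]=\int E[F(\phi^2+2\ell_\gamma)]\,\mu_{xy}(d\gamma).$$
With four points, the same holds with two paths and a sum over the three pairings. All vertices visited by $\gamma$ lie in one cluster of $\phi^2+2\ell_\gamma$.

(iv) The restriction of $\phi$ to a set of vertices is the GFF of a network, called the \emph{trace} on this set. The walk and the excursion measures of the trace are obtained by recording only the visits to this set. In particular, adding an independent centred Gaussian variable of variance $\tau$ to $\phi_v$ yields the GFF of a new network: attach to $v$ a pendant edge of resistance $\tau$, take the trace on all vertices except $v$, and rename the endpoint of this edge $v$. We call this \emph{adding noise $\tau$ at $v$}.

\subsection{The lattice model and its dynamics}

Let $\T=(\R/\Z)^3$, $\dd=2^{-n}$ and $\T_\dd=(\dd\Z/\Z)^3$. For a function $u$ on $\T_\dd$, we write $u(f)=\dd^3\sum_xu_xf(x)$. Let $X_\dd$ be the GFF on $\T_\dd$ with conductances $\dd$ between neighbours and killing rates $\dd^3$. Its Green's function satisfies $G_\dd(x,y)\asymp(|x-y|+\dd)^{-1}$ and $\dd^3\sum_yG_\dd(x,y)=1$.

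Fix $\lambda>0$ and $a\in\R$, and let $a_\dd$ be the sum of $a$ and of the usual diverging mass counterterm. The lattice $\varphi^4$ field $\Phi_\dd$ has the law of $X_\dd$ reweighted by
$$\exp\Bigl(-\dd^3\sum_x\bigl(\tfrac\lambda4\phi_x^4-\tfrac12a_\dd\phi_x^2\bigr)\Bigr).$$
To define the clusters of \emph{any} lattice function $u$, we interpolate it linearly along the edges and add independent Brownian bridges from $0$ to $0$ of duration $1/\dd$. The same bridges are used for all $u$, so that positive clusters grow when $u$ increases. The clusters of $\Phi_\dd$ are those of the random-cluster representation of the model \cite{GPPS}. By Lupu's coupling, they are also the clusters of the cable-graph loop-soup reweighted by the above function of its occupation times, that is, of Symanzik's interacting loops.

Let $\xi$ be a space-time white noise on $\R\times\T$, and $\xi_\dd$ its averages over the lattice cells. The laws of $X_\dd$ and $\Phi_\dd$ are invariant for
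\begin{equation}\label{dyn}
\begin{aligned}
(\partial_t+1-\Delta_\dd)X_\dd&=\sqrt2\,\xi_\dd,\\
(\partial_t+1-\Delta_\dd)\Phi_\dd&=-\lambda\Phi_\dd^3+a_\dd\Phi_\dd+\sqrt2\,\xi_\dd .
\end{aligned}
\end{equation}
We take the stationary solution of the first equation. The solutions of the (renormalized) continuum equations are denoted by $X$ and $\Phi$, and $\mathcal C^\beta$ is the H\"older--Besov space.

\begin{thmA}
The law of $\Phi_\dd$ converges in $\mathcal C^{-1/2-\eps}$ to the $\Phi^4_3$ measure, which is the invariant law of $\Phi$. Take initial conditions $\Phi_\dd(0)$ and $\Phi(0)$ with these laws, independent of $\xi$, and such that $\Phi_\dd(0)\to\Phi(0)$ almost surely. Then $Z=\Phi(1)-X(1)$ is a continuous function, and
$$\max_{\T_\dd}|\Phi_\dd(1)-X_\dd(1)-Z|\to0\quad\hbox{in probability.}$$
\end{thmA}

For the first assertion, see \cite{GH,HM} and \cite[Section 6]{CGW}. The second one comes from \cite{HM,ZZ}, together with global existence \cite{MW}. The main statements of \cite{HM,ZZ} only display the convergence of $\Phi_\dd$ as a distribution. Their proofs solve the equation for the difference $\Phi_\dd-X_\dd$, and bound its H\"older norm at positive times in probability, uniformly in $\dd$. This gives the uniform convergence. (In \cite[Section 4]{ZZ}, this difference is $u_2^\eps+u_3^\eps$.)

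We also use the change of variables of Jagannath and Perkowski \cite[Section 2]{JP}; see \cite{BDFT} for rough initial conditions. Other values of $\lambda$ and $a$ than those of \cite{JP} only change the coefficients.

\begin{thmB}
For small $\eps>0$, there are processes $H$, $Y$ and $Z_0,\dots,Z_3$, which are functions of $\xi$, with the following properties on the time interval $[1/2,1]$. The process $H$ is continuous in $\mathcal C^{1-\eps}$ and the $Z_i$ are continuous in $\mathcal C^{-1/2-\eps}$. The process $U=e^H(\Phi-X)-Y$ is continuous in $\mathcal C^{3/2-\eps}$ and solves the classically well-posed equation
\begin{equation}\label{JPeq}
(\partial_t+1-\Delta)U=-2\nabla H\cdot\nabla U+Z_3U^3+Z_2U^2+Z_1U+Z_0 .
\end{equation}
\end{thmB}

This change of variables is performed for mollified noise and then passes to the limit. Hence, adding a bounded function $g(t)$ to the equation for $\Phi$ amounts to adding $e^Hg$ to the right-hand side of \eqref{JPeq}.

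\section{The fine-mesh limit}\label{Slimit}

\subsection{Statement}

To each cluster $C$ of a lattice function $u$, we associate the measure $\nu_C$ that gives mass $\dd^3|u_x|$ to each vertex $x$ of $C$. Thus $u(f)=\sum_C\sigma_C\nu_C(f)$. We say that families of signed measures $(\sigma_C\nu_C)$ converge to $(\sigma_k\nu_k)_{k\ge1}$ if they can be enumerated so that the $k$-th term converges weakly for each $k$, and if moreover $\sum_C\nu_C(1)^2\to\sum_k\nu_k(1)^2<\infty$.

\begin{thm}\label{main}
Let $\lambda>0$ and $a\in\R$. There exist random finite non-zero measures $\nu_1,\nu_2,\dots$ on $\T$, listed by decreasing mass, an independent sequence of independent fair signs $(\sigma_k)$, and a $\Phi^4_3$ field $\Phi$, such that:
\begin{enumerate}
\item As $\dd\to0$, the field $\Phi_\dd$ and the family $(\sigma_C\nu_C)$ of its clusters converge jointly in law to $\Phi$ and $(\sigma_k\nu_k)$.
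\item For each smooth $f$, almost surely $\Phi(f)=\sum_k\sigma_k\nu_k(f)$.
\item Almost surely, the support of each $\nu_k$ is connected, and its Hausdorff and box-counting dimensions are equal to $5/2$.
\end{enumerate}
\end{thm}

\subsection{A criterion}

Let $\mathcal M$ be the locally compact space of finite positive measures on $\T$. We encode the clusters by the finite measure $\Lambda$ on $\mathcal M$ that has an atom of weight $\nu_C(1)^2$ at each $\nu_C$. Its total mass is $S=\sum_C\nu_C(1)^2$, and it is supported in $\{\nu:\nu(1)^2\le S\}$. So $\Lambda$ stays in a compact set when $S$ is bounded. It is determined by the continuous statistics
\begin{equation}\label{stat}
\sum_C\nu_C(1)^2\,\nu_C(g_1)\cdots\nu_C(g_p),\qquad p\ge0,\quad g_j\ge0\hbox{ continuous}.
\end{equation}

Next, cut $\T$ into cubes $Q$ of dyadic side $\rho$, and let $Q^*$ be the concentric cube of side $3\rho$. Two vertices of a cluster $C$ are \emph{$(\rho,m)$-linked} if their cubes are joined by a chain of touching cubes that all satisfy $\nu_C(Q^*)\ge m$. Set
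$$S_{\rho,m}=\sum_C\nu_C\otimes\nu_C\bigl(\hbox{$(\rho,m)$-linked pairs}\bigr)\le S.$$
A superscript $+$ means that only positive clusters are counted. The following observation is immediate and important: \emph{the statistics \eqref{stat} and $S_{\rho,m}$, restricted to positive clusters, are non-decreasing functions of $u$.}

\begin{lemma}\label{crit}
Let $u_\dd$ be random lattice functions whose cluster signs satisfy (i). Suppose that $\Lambda$ or $\Lambda^+$ converges in law, and that for all $\rho$ and $\eps>0$,
\begin{equation}\label{nodust}
\lim_{m\to0}\limsup_{\dd\to0}P[S^+-S^+_{\rho,m}>\eps]=0.
\end{equation}
Then $u_\dd$ and $(\sigma_C\nu_C)$ converge jointly in law to $\sum_k\sigma_k\nu_k$ and $(\sigma_k\nu_k)$, where the signs are fair and independent of everything else, and the $\nu_k$ have connected supports.
\end{lemma}

\begin{proof}
By symmetry, $S$ is tight and \eqref{nodust} holds for $S-S_{\rho,m}$. Clusters of mass less than $m$ do not contribute to $S_{\rho,m}$, so subsequential limits of $\Lambda$ have no atom at the zero measure. At most $S/m^2$ clusters have mass at least $m$. Hence, along a subsequence, $(\sigma_C\nu_C)$ converges in law to some $(\sigma_k\nu_k)$ with independent fair signs. The law of a point process is determined by that of its thinning with parameter $1/2$, so the limit is unique.

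The contribution to $u_\dd(f)$ of the clusters of mass less than $m$ has conditional variance at most $\|f\|_\infty^2(S-S_{\rho,m})$. This gives the joint convergence with the field. The limiting series converges almost surely because $\sum_k\nu_k(1)^2<\infty$.

Finally, suppose that the support of $\nu_k$ splits into two non-empty compact sets $A$ and $B$ at distance more than $20\rho$. Every chain from $A$ to $B$ contains a cube $Q$ such that $Q^*$ is at positive distance from this support. In an almost sure coupling, this forces $\liminf_\dd(S-S_{\rho,m})\ge\nu_k(A)\nu_k(B)>0$ for all $m$. By \eqref{nodust}, this has probability zero.
\end{proof}

\section{The free field}\label{Sfree}

The goal of this section is the following statement.

\begin{proposition}\label{free}
The fields $X_\dd$ satisfy the assumptions of Lemma~\ref{crit}.
\end{proposition}

\subsection{Adding noise at one vertex}

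Consider a network with a set $T$ of distinguished vertices, called \emph{terminals}. Let $F$ be a function of the partition of $T$ induced by the clusters. We write $F^{CC'}$ for its value after merging the clusters $C$ and $C'$, and similarly for three clusters. For a vertex $v$, put
$$C_0=C(v),\qquad A_C=\sum_{x\in C}w_{vx}|\phi_x|.$$

\begin{lemma}\label{formula}
If noise $\tau$ is added at $v\notin T$, then at $\tau=0$,
$$\frac{d}{d\tau}E[F]=-E\Bigl[\sum_{\{C,C'\}}A_CA_{C'}\bigl(F^{C_0CC'}-F^{C_0C}-F^{C_0C'}-F^{CC'}+2F\bigr)\Bigr],$$
where the sum is over unordered pairs of distinct clusters other than $C_0$. The bracket vanishes unless each of $C_0$, $C$ and $C'$ contains a terminal.
\end{lemma}

\begin{proof}
The last assertion is checked directly. Differentiating $G^{-1}$ gives $w_{xy}'=w_{xv}w_{vy}$ for distinct $x,y\ne v$, and $w_{xv}'=-w_vw_{xv}$.

Let $\bar F$ be the conditional expectation of $F$ given the values at the vertices, and let $\partial_v=\partial/\partial\phi_v$. For an edge $e$ that is open with probability $1-e^{-s}$, the derivative in $s$ of an expectation is the mean effect of declaring $e$ open. By \eqref{open}, for $\phi_v\neq0$,
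\begin{align*}
\partial_v\bar F&=\sigma_{C_0}E\Bigl[\sum_C2\cdot1_{\sigma_C=\sigma_{C_0}}A_C(F^{C_0C}-F)\Bigm|\phi\Bigr],\\
\partial_v^2\bar F&=E\Bigl[\sum_{C,C'}4\cdot1_{\sigma_C=\sigma_{C'}=\sigma_{C_0}}A_CA_{C'}(F^{C_0CC'}-F^{C_0C}-F^{C_0C'}+F)\Bigm|\phi\Bigr].
\end{align*}
The last sum is over ordered pairs and includes $C=C'$. When $\phi_v=0$, the vertex $v$ is isolated and is not a terminal, so that $F^{C_0C}=F$. Hence $\partial_v\bar F$ is continuous at $\phi_v=0$.

The law of $\phi$ evolves by the heat equation in $\phi_v$, and $\bar F$ depends on $\phi_v$ and the $w_{xv}$ only through their products. Therefore
$$\frac d{d\tau}E[F]=\tfrac12E[\partial_v^2\bar F]-E[w_v\phi_v\partial_v\bar F]+\sum_{\{x,y\}}w_{xv}w_{vy}E\Bigl[\frac{\partial\bar F}{\partial w_{xy}}\Bigr].$$
With $M=\sum_xw_{vx}\phi_x=\sum_C\sigma_CA_C$, Gaussian integration by parts gives
$$E[w_v\phi_v\partial_v\bar F]=E[\partial_v^2\bar F]+E[M\partial_v\bar F].$$
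The derivative is thus a sum of three terms, in which we average over the signs using (i). Writing $D_C=F^{C_0C}-F$, they are
\begin{align*}
-\tfrac12E[\partial_v^2\bar F]&=E\Bigl[\sum_CA_C^2D_C-\sum_{\{C,C'\}}A_CA_{C'}(F^{C_0CC'}-F^{C_0C}-F^{C_0C'}+F)\Bigr],\\
-E[M\partial_v\bar F]&=-E\Bigl[\sum_CA_C(A_C+A_{C_0})D_C\Bigr],\\
\sum_{\{x,y\}}w_{xv}w_{vy}E\Bigl[\frac{\partial\bar F}{\partial w_{xy}}\Bigr]&=E\Bigl[\sum_CA_CA_{C_0}D_C+\sum_{\{C,C'\}}A_CA_{C'}(F^{CC'}-F)\Bigr].
\end{align*}
The terms containing $D_C$ cancel, and the formula follows.
\end{proof}

Two clusters are controlled by the following bound, in which $A_C$ depends on $v$.

\begin{lemma}\label{two}
For any two vertices $z\neq z'$,
$$\sum_vE\bigl[A_{C(z')};\ z\lr v,\ z'\nlr v\bigr]\le2\Bigl(\sum_x\kappa_x\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\bar F$ now be the conditional probability that $z$ and $z'$ are in the same positive cluster. It is a locally Lipschitz and non-decreasing function of $\phi$. Differentiating \eqref{open} as above, and using that two distinct clusters are both positive with probability $1/4$, we get
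$$E[\partial_v\bar F]\ge\tfrac12E[A_{C(z')};\ z\lr v,\ z'\nlr v].$$
Since $G^{-1}1=\kappa$, integration by parts gives $\sum_vE[\partial_v\bar F]=E[\bar F\sum_x\kappa_x\phi_x]$. The variance of $\sum_x\kappa_x\phi_x$ is $\sum_x\kappa_x$.
\end{proof}

\subsection{Terminals and hubs}

Fix $k\ge2$, $b\in(0,1]$, and smooth functions $f_1,\dots,f_k:\T\to[0,1]$ with disjoint supports. Let $\N$ be the network obtained from $\T_\dd$ by adding terminals $z_1,\dots,z_k$, with
$$w_{xz_i}=\dd^3f_i(x),\qquad\kappa_x=\dd^3\Bigl(1-\sum_if_i(x)\Bigr),\qquad\kappa_{z_i}=b^{-2}.$$
Conditionally on vanishing at the terminals, its GFF is $X_\dd$. Also, $G(z_i,z_i)\le b^2\le1$.

\begin{proposition}\label{term}
The law of the partition of the terminals in $\N$ converges as $\dd\to0$.
\end{proposition}

Until this is proved, constants may depend on $k$, $b$ and the $f_i$. Let $r\asymp\dd^\alpha$ be dyadic, where $\alpha>0$ is a small absolute constant to be chosen later. We first build a second network $\N'$, with one extra vertex in each cube of side $r$.

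Cut $\T$ into cubes of side $r$. Call a site \emph{black} if it lies in the concentric cube of side $r/2$, and \emph{white} otherwise. Add noise $\tau_*=r^2\dd^{-3}$ at all black sites. By (iv), two black sites of the same cube are then joined by the conductance $\tau_*^{-2}G^\flat(x,y)$. Here $G^\flat$ is the lattice Green's function with zero boundary conditions on the white sites and killing rate $\dd^3(1+r^{-2})$. In the concentric cube of side $r/4$, we have $G^\flat\gtrsim1/r$, and therefore $w_{xy}\gtrsim\dd^6r^{-5}$.

Let $\chi$ be a smooth probability density supported in $[-1/8,1/8]^3$. For the cube with centre $x_0$, put $p(x)=\dd^3r^{-3}\chi((x-x_0)/r)$ and $|p|=\sum_xp(x)$. For a small constant $\theta>0$, we can subtract $\theta rp(x)p(y)/|p|$ from each $w_{xy}$ and keep it non-negative. We do so, and add a vertex at $x_0$, the \emph{hub}, joined to each $x$ by the conductance $\theta rp(x)$. The star--mesh transformation shows that the law of the field off the hubs is unchanged. Doing this in every cube defines $\N'$. The value at a hub is the $p$-average of the field of $\N$, plus an independent centred Gaussian variable of variance
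\begin{equation}\label{hubvar}
\tau_*\sum_x\frac{p(x)^2}{|p|^2}+\frac1{\theta r|p|}\asymp\frac1r .
\end{equation}

We consider three pairs made of a network and a set $K$ of vertices:
\begin{equation}\label{pairs}
(\N,\hbox{ white sites}),\qquad(\N',\hbox{ white sites}),\qquad(\N',\hbox{ hubs}).
\end{equation}
Put $s=\dd$ in the first two cases and $s=r$ in the third. We say that the walk \emph{dies} when it is killed or hits a terminal. Let $g$ be the Green's function of the walk stopped at that time. It is the covariance of the field conditioned to vanish at the terminals, so that
\begin{equation}\label{green}
g(x,y)\asymp\frac1{|x-y|}\ \hbox{ if }|x-y|\ge4r,\qquad g(x,y)\lesssim\frac1{|x-y|+s}\ \hbox{ if }x,y\in K.
\end{equation}
Before dying, the walk makes jumps of length at most $r$.

Let $R=r^{1/4}$. The walk from $v$ dies before leaving $B(v,R)$ with probability $O(R^2)$. Indeed, this holds for the lattice walk, and by (iv) the walks on $\N$ and $\N'$ have the same trace on the white sites and terminals. For $A\subset K$, let $\Esc_v(A)$ be the probability that the walk from $v$ leaves $B(v,R)$ before dying, without having visited $A$.

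\begin{lemma}\label{hit}
For every $M$, there is $\beta>0$ such that the following holds for small $\dd$, for each pair in \eqref{pairs} and each $v\notin T$. The probability that the walk from $v$ leaves $B(v,R)$ before dying, and that the set $A$ of vertices of $K$ visited by then satisfies $\Esc_v(A)>r^\beta$, is at most $r^M$.
\end{lemma}

\begin{proof}
Capacities are taken with respect to $g$, and $L$ is a large constant.

Start the walk at $x$ and stop it when it leaves $B(x,h)$, where $r^{2/3}\le h\le R$. Let $U$ be the set of points of $K$ whose distance to $x$ is in $[h/2L,h/L]$. It has $n\asymp(h/s)^3$ points. By \eqref{green}, if $L$ is large, the local times satisfy $E[\ell(u)]\asymp1/h$ and $E[\ell(u)\ell(u')]\lesssim g(u,u')/h$ on $U$. Moreover,
$$\sum_{u'\in U}g(u,u')\lesssim n/h,\qquad\sum_{u'\in U}g(u,u')^2\lesssim n/h^2.$$
Consider the measure $(h/n)\ell$ on $U$. Its mass has first and second moments of order one, and its expected energy is $O(1/h)$. So, with probability at least some $c_1>0$, the visited part of $K$ has capacity at least $c_1h$. We call this a successful trial.

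Let $R_j=L^jr^{1/2}$, and let $J\asymp\log(1/r)$ be the largest index with $R_J\le R$. Fix an integer $q$. While the walk crosses the shell $B(v,2R_j)\setminus B(v,R_j)$, it makes $q$ successive trials with $h=R_j/4q$, started at its exits from the balls of radii $R_j(1+(i-\frac12)/q)$, $1\le i\le q$. Call the shell good if one of these trials succeeds. By the Markov property, the probability of leaving $B(v,R)$ alive with fewer than $J/2$ good shells among the first $J$ is at most $2^J(1-c_1)^{qJ/2}$. This is at most $r^M$ if $q$ is large.

A good shell contains a set $A_j\subset A$ with $\mathrm{cap}(A_j)\gtrsim R_j/q$. Consider a second walk, at its exit from $B(v,3R_j)$. By \eqref{green}, it then hits $A_j$ with probability at least $c\,\mathrm{cap}(A_j)/R_j$. It does so after leaving $B(v,R_{j+1})$ with probability $O(\mathrm{cap}(A_j)/(LR_j))$. For large $L$, it therefore hits $A_j$ before leaving $B(v,R_{j+1})$ with probability at least $c_2/q$. With $J/2$ good shells, we get $\Esc_v(A)\le(1-c_2/q)^{J/2}\le r^\beta$.
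\end{proof}

\subsection{Comparing two meshes}

\begin{lemma}\label{reduce}
There is $c>0$ such that, for each pair in \eqref{pairs}, the laws of the partition of $T$ in the network and in its trace on $K\cup T$ are at total variation distance $O(\dd^c)$.
\end{lemma}

\begin{proof}
Add noise $\tau$ at each of the $O(\dd^{-3})$ vertices outside $K\cup T$. Fix $\dd$ and let $\tau\to\infty$. The conductances within $K\cup T$ converge to those of the trace. The other ones are $O(1/\tau)$, and $O(1/\tau^2)$ between two noisy vertices, while the noisy values are of order $\sqrt\tau$. So the noisy vertices become isolated, and the law of the partition converges to its law in the trace. It therefore suffices to bound $\int_0^\infty|\frac d{d\tau}E[F]|\,d\tau$ for $|F|\le1$.

Adding noise decreases $G^{-1}$ as a quadratic form. Hence, for all $\tau$, we have $w_v\lesssim1$ and $\sum_x\kappa_x\lesssim1$. All variances are $O(\dd^{-3}+\tau)$, and those of the terminals are bounded below.

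Say that $z_i$ is \emph{near} $v$ if the support of $f_i$ meets $B(v,2R)$. For small $\dd$, at most one terminal is near $v$. Let $\mathcal E$ be the event that $z\lr v$, that $C(z)$, $C(z')$ and $C(z'')$ are distinct, and that $C(z')$ contains no near terminal. By Lemma~\ref{formula}, $|\frac d{d\tau}E[F]|$ is at most a constant times the sum, over noisy vertices $v$ and triples of terminals, of
$$I_v=E\bigl[A_{C(z')}A_{C(z'')};\ \mathcal E\bigr].$$

\emph{Excursions.} Let $e_v=\sum_xw_{vx}P_x$ be the measure on excursions from $v$ in the noisy network. By (iv), each excursion starts by crossing a pendant edge of conductance $1/\tau$. Its visits to $K\cup T$ are then those of the walk from $v$ in the network without noise. So, for events that concern the visits to $K\cup T$ until a given terminal is reached,
\begin{equation}\label{exc}
e_v(\cdot)\le\tau^{-1}P_v(\cdot),
\end{equation}
where $P_v$ is the law of this last walk.

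\emph{The third cluster.} Condition on $C(v)$ and $C(z')$, and assume that they do not contain $z''$. Let $\phi'$ be the GFF in their complement, extended by zero, and let $G'$ be its covariance. By (i) and (ii), the conditional mean of $A_{C(z'')}$ is
$$E\Bigl[\mathrm{sgn}(\phi'_{z''})\sum_xw_{vx}\phi'_x\Bigr]\le\sum_xw_{vx}\frac{G'(x,z'')}{G'(z'',z'')^{1/2}}\le\sum_xw_{vx}\frac{G'(x,z'')}{G'(z'',z'')}.$$
This is at most the $e_v$-mass of the excursions that reach $z''$ before $C(z')\cap K$. By \eqref{exc}, it is at most $1/\tau$, and also
\begin{equation}\label{third}
E[A_{C(z'')}\mid C(v),C(z')]\lesssim\tau^{-1}\bigl(R^2+\Esc_v(C(z')\cap K)\bigr).
\end{equation}

\emph{Extreme values of $\tau$.} The same argument, conditioning only on $C(v)$, gives $E[A_{C(z')};z'\nlr v]\le1/\tau$. Hence $I_v\le\tau^{-2}$, and the range $\tau\ge\dd^{-4}$ contributes $O(\dd)$. For $\tau\le\dd^7$, we have $I_v\le E[(\sum_xw_{vx}|\phi_x|)^2]\lesssim\dd^{-3}$, and this range also contributes $O(\dd)$.

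\emph{The second cluster.} Now let $\dd^7\le\tau\le\dd^{-4}$. Apply Lemma~\ref{hit} with $M$ such that $r^M\le\dd^{23}$; we may assume that $\beta\le1/2$. Let $\mathcal B$ be the event that $C(z')$ contains neither $v$ nor a near terminal, and that $\Esc_v(C(z')\cap K)>r^\beta$. By Dynkin's isomorphism,
$$E[A_{C(z')}|\phi_{z'}|;\mathcal B]=\sum_xw_{vx}E[\phi_x\phi_{z'};\ x\lr z',\ \mathcal B]\le\sum_xw_{vx}\,\mu_{xz'}(\mathcal B'),$$
where $\mathcal B'$ is the set of paths $\gamma$ that avoid $v$ and the near terminals, and satisfy $\Esc_v(\gamma\cap K)>r^\beta$. Stop these paths at their first visit to $z'$, and use $G(z',z')\le1$ and \eqref{exc}. A walk from $v$ that reaches $z'$ and avoids the near terminals must leave $B(v,R)$ before dying. Lemma~\ref{hit} therefore bounds the last sum by $r^M/\tau$.

Since $\|A_{C(z')}\|_{L^2}\lesssim\dd^{-2}$ and $P[|\phi_{z'}|\le\dd^{12}]\lesssim\dd^{12}$, we deduce that
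$$E[A_{C(z')};\mathcal B]\lesssim\dd^{-12}r^M\tau^{-1}+\dd^{-2}\dd^6\lesssim\dd^4.$$
Together with \eqref{third} and Lemma~\ref{two}, this gives
$$\sum_vI_v\lesssim\frac1\tau\sum_v\Bigl(r^\beta E[A_{C(z')};z\lr v,z'\nlr v]+\dd^4\Bigr)\lesssim\frac{r^\beta+\dd}\tau.$$
The integral of this over $[\dd^7,\dd^{-4}]$ is $O((r^\beta+\dd)\log(1/\dd))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{term}]
The first two pairs in \eqref{pairs} have the same trace. By Lemma~\ref{reduce}, up to an error $O(\dd^c)$, we can thus replace $\N$ by the trace of $\N'$ on the hubs and terminals. We compare these traces for the meshes $\dd$ and $\dd/2$, with the same $r$. They have the same $O(r^{-3})$ vertices.

In $\N$, the terminal values $(y_i)$ have the inverse covariance matrix
$$\bigl(b^{-2}+\dd^3\textstyle\sum_xf_i(x)\bigr)1_{i=j}-E[X_\dd(f_i)X_\dd(f_j)],$$
which is at least $b^{-2}$ times the identity. Given these values, the field is $X_\dd+\sum_iy_iG_\dd f_i$, where $G_\dd f=\dd^3\sum_xG_\dd(\cdot,x)f(x)$. By the maximum principle,
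$$G_\dd f=(1-\Delta)^{-1}f+O(\dd^2\|f\|_{C^4}).$$
Recalling \eqref{hubvar}, we see that the Green's function of the trace is expressed through Riemann sums of functions that are smooth at scale $r$. Hence the two Green's functions differ by $O(\dd r^{-c_0})$, for an absolute constant $c_0$.

Their eigenvalues lie between a constant and $O(r^{-4})$. So, after increasing $c_0$, the conductances differ by $O(\dd r^{-c_0})$, and the two fields are at total variation distance $O(\dd r^{-c_0})$. By \eqref{open}, after increasing $c_0$ once more, the same holds for the sets of open edges. We choose $\alpha=1/(2c_0)$. The laws of the partition for $\dd$ and $\dd/2$ are then within a positive power of $\dd$, which is summable over dyadic $\dd$.
\end{proof}

\subsection{From terminals to measures}

We now prove that $\Lambda$ converges in law for $X_\dd$. By (i), $S$ is a conditional expectation of $X_\dd(1)^2$, and $X_\dd(1)$ is a standard Gaussian variable. So $E[S]=1$, and $S$ has an exponential moment, uniformly in $\dd$.

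Let $\mathcal P$ be a partition of $\{1,\dots,k\}$ into blocks of size at least two, and put
$$m_\dd(f_1,\dots,f_k)=E\Bigl[\prod_{B\in\mathcal P}\sum_C\prod_{i\in B}\nu_C(f_i)\Bigr].$$
Let $\mathcal E$ be the event that, in $\N$, the terminals of each block are connected. We claim that, uniformly in $\dd$ as $b\to0$,
\begin{equation}\label{expand}
P[\mathcal E]=(b\sqrt{2/\pi})^k\,m_\dd(f_1,\dots,f_k)+O(b^{k+1}).
\end{equation}

The field of $\N$ has a density $1+O(b)$ in $L^2$ with respect to the law of $X_\dd$ and of independent $N(0,b^2)$ variables $y_i$. Condition on these and on the clusters $C$ of $X_\dd$. The indicators $J_{iC}$ that $z_i$ is joined to $C$ by an open edge are independent, with means $1-\exp(-2(y_i\sigma_C)_+\nu_C(f_i))$. Set
$$N=\prod_{B\in\mathcal P}\sum_C\prod_{i\in B}J_{iC}.$$
Expanding the exponentials and averaging over the $y_i$ shows that $E[N]$ equals the right-hand side of \eqref{expand}.

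Let $W$ be the number of pairs $(i,C)$ such that $J_{iC}=1$ and $C$ is joined to at least two terminals. Then $N\le W^k$. If $\mathcal E$ holds or if $N\ge1$, then each terminal is joined to such a cluster. If in addition $W\le k$, this cluster is unique, and $N=1_{\mathcal E}=1$. Hence $|N-1_{\mathcal E}|\le W^k1_{W>k}$.

Put $q=2\max_i|y_i|\sqrt S$, so that $J_{iC}$ has mean at most $q\,\nu_C(1)/\sqrt S$. If $q\le1/2$, then conditionally
$$E[q^{-W}]\le\prod_C\bigl(1+2^k\nu_C(1)^2/S\bigr)\le\exp(2^k),$$
so that $E[W^k;W>k]\lesssim q^{k+1}$. If $q>1/2$, then $W$ is at most $k$ times a sum of independent indicators of total mean $O(q^2)$, so that $E[W^k]\lesssim q^{2k}$. All $L^p$ norms of $q$ are $O(b)$, and \eqref{expand} follows.

By \eqref{expand} and Proposition~\ref{term}, $m_\dd(f_1,\dots,f_k)$ converges whenever the $f_i$ are smooth with disjoint supports. Now $m_\dd$ is a positive measure on $\T^k$ of bounded mass. For a cube $Q$ of side $3\rho\ge\dd$,
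$$\Bigl\|\sum_C\nu_C(Q)^2\Bigr\|_{L^2}\le\|X_\dd(1_Q)\|_{L^4}^2\lesssim\rho^5.$$
By the Cauchy--Schwarz inequality, whether or not $i$ and $j$ are in the same block,
$$m_\dd(x_i\in Q,\ x_j\in Q)\le E\Bigl[S^{(k-2)/2}\sum_C\nu_C(Q)^2\Bigr]\lesssim\rho^5.$$
So the $\rho$-neighbourhoods of the diagonals have mass $O(\rho^2)$, and $m_\dd$ converges weakly.

It follows that all joint moments of the statistics \eqref{stat} converge. These moments determine the limiting law. Indeed, $S$ has an exponential moment, and the other statistics are bounded by constants times powers of $S$. For a polynomial $\Pi$ in the statistics, the numbers $E[\Pi S^n]$ therefore determine $E[\Pi\mid S]$, and given $S$ the statistics are bounded. Hence $\Lambda$ converges in law.

\subsection{Clusters carry mass along their paths}

It remains to prove \eqref{nodust} for $X_\dd$. Here we use that two random walks in three dimensions intersect with positive probability.

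The measure $\mu=\dd^6\sum_{x,y}\mu_{xy}$ is the law of a walk started at a uniform site and stopped when its clock $t(\gamma)=\dd^3\sum_x\ell_\gamma(x)$ reaches an independent standard exponential time. Let $\nu_\gamma$ be the measure carried by the cluster of $\gamma$ for the field $(X_\dd^2+2\ell_\gamma)^{1/2}$. By Dynkin's isomorphism,
\begin{equation}\label{dust1}
E[S-S_{\rho,m}]\le(P\otimes\mu)\bigl(\gamma\hbox{ visits a cube $Q$ with }\nu_\gamma(Q^*)<m\bigr).
\end{equation}

Fix $Q$. Given $X_\dd$, let $\mathcal D$ be the set of paths with both endpoints in $Q^*$ and $\nu_\gamma(Q^*)<m$. Put $I(\gamma,\gamma')=\dd^3\sum_x\ell_\gamma(x)\ell_{\gamma'}(x)$. Then
$$\iint I^2\,d\mu\,d\mu=4\dd^6\sum_{x,y}G_\dd(x,y)^2\lesssim1,$$
and, by Jensen's inequality,
$$\iint_{\mathcal D\times\mathcal D}I\,d\mu\,d\mu=\dd^3\sum_x\Bigl(\int_{\mathcal D}\ell_\gamma(x)\,d\mu\Bigr)^2\ge\Bigl(\int_{\mathcal D}t\,d\mu\Bigr)^2.$$
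So the intersecting pairs in $\mathcal D\times\mathcal D$ have measure at least a constant times $(\int_{\mathcal D}t\,d\mu)^4$.

For such a pair, the two paths lie in one cluster of $X_\dd^2+2\ell_\gamma+2\ell_{\gamma'}$. The measure of this cluster is at most $\nu_\gamma+\nu_{\gamma'}$. The four-point isomorphism therefore gives
$$E\Bigl[\Bigl(\int_{\mathcal D}t\,d\mu\Bigr)^4\Bigr]\lesssim E\Bigl[\sum_C\nu_C(Q^*)^41_{\nu_C(Q^*)<2m}\Bigr]\le4m^2E[S]=4m^2.$$
Since $t$ is exponential under $\mu$, it follows that $E[\mu(\mathcal D)]\to0$ as $m\to0$, uniformly in $\dd$.

Finally, if one picks $\gamma$ under $\mu$ and two times $t_1<t_2<t(\gamma)$ under Lebesgue measure, the subpath $\gamma[t_1,t_2]$ is again distributed according to $\mu$. Passing to a subpath decreases $\nu_\gamma$. So, if $t^*$ is the time spent in $Q^*$,
$$E\int\tfrac12(t^*)^2\,1_{\nu_\gamma(Q^*)<m}\,d\mu\le E[\mu(\mathcal D)].$$
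Also, $\mu(\gamma\hbox{ visits }Q,\ t^*\le u)\to0$ as $u\to0$, uniformly in small $\dd$. Summing over the finitely many cubes, we see that the right-hand side of \eqref{dust1} tends to $0$ with $m$, uniformly in small $\dd$. This proves Proposition~\ref{free}.

\section{The interacting field}\label{Sint}

We work with the coupling of Theorem~A, and with Brownian bridges that are independent of it. From now on, $\Phi_\dd$ and $X_\dd$ denote the fields at time $1$.

We will use the following remark several times. If $f$ is a fixed trigonometric polynomial, the Cameron--Martin density of $X_\dd+f$ with respect to $X_\dd$ is bounded in $L^2$. So events of small probability for $X_\dd$ have small probability for $X_\dd+f$, uniformly in $\dd$. Moreover, by Theorem~A, $\Phi_\dd+1\le X_\dd+n$ with high probability when the constant $n$ is large. In particular, $S^+(\Phi_\dd+1)$ is tight.

\subsection{The level zero is not exceptional}

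\begin{proposition}\label{stable}
Let $\Pi(u)$ be one of the statistics \eqref{stat} for the positive clusters of $u$. For all $\eps>0$,
$$\lim_{\eta\to0}\limsup_{\dd\to0}P\bigl[\Pi(\Phi_\dd+\eta)-\Pi(\Phi_\dd-\eta)>\eps\bigr]=0.$$
\end{proposition}

\begin{proof}
For $s\in(0,1/2)$, let $\Phi^{\pm}_\dd$ and $\Phi^\pm$ be the values at time $1$ of the lattice and continuum solutions, when the term $\pm1_{[1-s,1]}(t)$ is added to the equation. This is a Cameron--Martin shift of $\xi$, with relative entropy $s/4$. The laws of $\Phi_\dd^\pm$ are therefore within total variation distance $\sqrt s$ of the law of $\Phi_\dd$.

Convergence in probability is preserved by absolutely continuous changes of measure, so Theorem~A applies to the shifted noise. The shift changes $X_\dd$ and $X$ by the same constant. Hence, for fixed $s$,
\begin{equation}\label{diffconv}
\Phi_\dd^\pm-\Phi_\dd\to\Phi^\pm-\Phi\quad\hbox{uniformly, in probability.}
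\end{equation}

We now show that almost surely, uniformly in space,
\begin{equation}\label{shift}
\Phi^\pm-\Phi=\pm s+o(s)\qquad\hbox{as }s\to0.
\end{equation}
Let $y$ be $e^H$ times the difference between the forced and the unforced solutions. By Theorem~B, $y(1-s)=0$, and on $[1-s,1]$,
$$(\partial_t+1-\Delta)y=-2\nabla H\cdot\nabla y+b_1y+b_2y^2+b_3y^3\pm e^H .$$
The coefficients $b_i$ are built from $U$ and the $Z_i$. They do not depend on $s$ and are bounded in $\mathcal C^{-1/2-\eps'}$, where $\eps'>0$ is as small as we like.

Let $\|y\|$ be the supremum over $[1-s,1]$ of the $\mathcal C^{1+2\eps'}$ norm. The terms other than $e^H$ have $\mathcal C^{-1/2-\eps'}$ norm $O(\|y\|+\|y\|^3)$, and they are locally Lipschitz in $y$. By the smoothing estimates for the heat semigroup, their contribution to Duhamel's formula has norm $O(s^{1/4-2\eps'}(\|y\|+\|y\|^3))$. The contribution of $e^H$ has norm $O(s^{1-2\eps'})$. For small $s$, the contraction principle therefore gives $\|y\|=O(s^{1-2\eps'})$.

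Measured in the supremum norm, the contribution of the terms other than $e^H$ is then $O(s^{3/4-\eps'}\|y\|)=o(s)$. Since $H$ is continuous, $y(1)=\pm se^{H(1)}+o(s)$. This is \eqref{shift}.

Let $\eta\le s/4$. By \eqref{diffconv} and \eqref{shift}, the inequalities $\Phi_\dd^-\le\Phi_\dd-\eta$ and $\Phi_\dd+\eta\le\Phi_\dd^+$ hold with probability at least $1-p(s)$ for all small $\dd$, where $p(s)\to0$ as $s\to0$. Since $\Pi$ is non-decreasing,
\begin{multline*}
E[\arctan\Pi(\Phi_\dd+\eta)-\arctan\Pi(\Phi_\dd-\eta)]\\
\le E[\arctan\Pi(\Phi_\dd^+)]-E[\arctan\Pi(\Phi_\dd^-)]+\pi p(s)\le\pi\bigl(\sqrt s+p(s)\bigr).
\end{multline*}
We conclude by letting $s\to0$ and using the tightness of $\Pi(\Phi_\dd+1)$.
\end{proof}

\subsection{Convergence}

Let $\mathcal G$ be the $\sigma$-field generated by $\xi$ and $\Phi(0)$.

\begin{lemma}\label{random}
Let $f$ be a $\mathcal G$-measurable random trigonometric polynomial that takes finitely many values. Then $\Lambda^+(X_\dd+f)$ converges in law, and \eqref{nodust} holds for $X_\dd+f$.
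\end{lemma}

\begin{proof}
Property \eqref{nodust} holds for each of the possible values of $f$, by Proposition~\ref{free} and the above remark. For the convergence, it suffices to show that $E[V\Psi(\Lambda^+(X_\dd+f))]$ converges when $f$ is deterministic, $\Psi$ is bounded and continuous, and $V\in L^2(\mathcal G)$.

By density, we may take $V=\psi(\Phi(0))e^{\xi(g)}$. Here $\psi$ is bounded, and $g$ has finitely many spatial Fourier modes, with continuous coefficients that are compactly supported in time. By independence and the Cameron--Martin formula, the expectation equals
$$E[V]\,E[\Psi(\Lambda^+(X_\dd+f+h_\dd))],\qquad h_\dd(x)=E[X_\dd(x)\xi(g)].$$
By \eqref{dyn}, $h_\dd$ is a trigonometric polynomial with fixed modes and converging coefficients. The same is true of $k_\dd=(1-\Delta_\dd)(f+h_\dd)$. The last expectation is equal to
$$E\Bigl[\Psi(\Lambda^+(X_\dd))\exp\bigl(X_\dd(k_\dd)-\tfrac12E[X_\dd(k_\dd)^2]\bigr)\Bigr].$$
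It converges, because $X_\dd$ and $\Lambda^+(X_\dd)$ converge jointly (Proposition~\ref{free} and Lemma~\ref{crit}) and the exponentials are bounded in $L^2$.
\end{proof}

Fix $\eta>0$. The function $Z$ is continuous and $\mathcal G$-measurable. We can therefore choose $f$ as in Lemma~\ref{random} such that $\|Z-\eta-f\|_\infty\le\eta/2$ with probability at least $1-\eta$. Put $u_\dd=X_\dd+f$. By Theorem~A, for small $\dd$, with probability at least $1-2\eta$,
$$\Phi_\dd-2\eta\le u_\dd\le\Phi_\dd .$$
On this event, each of the statistics of Proposition~\ref{stable} satisfies
$$0\le\Pi(\Phi_\dd)-\Pi(u_\dd)\le\Pi(\Phi_\dd)-\Pi(\Phi_\dd-2\eta).$$
The right-hand side tends to $0$ in probability when $\dd\to0$ and then $\eta\to0$. For each $\eta$, any finite family of the $\Pi(u_\dd)$ converges jointly in law. So the same is true of the $\Pi(\Phi_\dd)$, and $\Lambda^+(\Phi_\dd)$ converges in law.

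On the same event, since $S^+_{\rho,m}$ is non-decreasing,
$$S^+(\Phi_\dd)-S^+_{\rho,m}(\Phi_\dd)\le\bigl(S^+(\Phi_\dd)-S^+(u_\dd)\bigr)+\bigl(S^+(u_\dd)-S^+_{\rho,m}(u_\dd)\bigr).$$
Choosing first $\eta$ and then $m$ small, we get \eqref{nodust} for $\Phi_\dd$.

By (i), the signs of the clusters of $\Phi_\dd$ are independent and fair, so Lemma~\ref{crit} applies. The limiting field is the $\Phi^4_3$ field, by Theorem~A. There are infinitely many non-zero $\nu_k$, because $\Phi=X+Z$ is not a signed measure. This proves (1), (2) and the connectedness in (3).

\subsection{Dimension}

Fix a small $\rho_1>0$. Consider the following two properties of a lattice function, required for all dyadic $\rho\in[\dd,\rho_0]$:

(a) $\nu_C(Q)\le\rho^{5/2}\log(1/\rho)$ for all positive clusters $C$ and all dyadic cubes $Q$ of side $\rho$.

(b) At most $\rho^{-5/2}\log^2(1/\rho)$ of these cubes meet a positive cluster of diameter at least $\rho_1$.

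We claim that for $X_\dd$ they hold with probability tending to $1$ as $\rho_0\to0$, uniformly in small $\dd$. For (a), the independence of the signs gives
\begin{equation}\label{levy}
P\bigl[\max_C\nu_C(Q)>t\bigr]\le2P\bigl[|X_\dd(1_Q)|>t\bigr].
\end{equation}
The right-hand side is at most $4\exp(-ct^2/\rho^5)$, and a union bound concludes.

For (b), we use \cite[Theorem 1.2]{CD1}: for the massless GFF on the cable graph of $\Z^3$, a positive cluster crosses the annulus between concentric boxes of sizes $n\le N$ with probability $O((n/N)^{1/2})$. By Markov's inequality, the analogue of (b) holds for this field, rescaled by $\dd$, in any fixed cube.

In a cube of side $1/4$, the law of $X_\dd$ is absolutely continuous with respect to that of the massless field, uniformly in $\dd$. Indeed, in the concentric cube of side $1/2$, each field is a Dirichlet field plus an independent (massive or massless) harmonic function. After multiplication by a smooth cut-off, these functions have tight Dirichlet energies, so that they act as Cameron--Martin shifts. The massive Dirichlet field has a density with respect to the massless one that is bounded in $L^2$, because $\dd^6\sum_{x,y}G(x,y)^2\lesssim1$ for the latter. Covering $\T$ with finitely many such cubes gives (b).

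The claim now extends to $X_\dd+n$ for every constant $n$. Both properties are preserved when the function decreases, so it extends to $\Phi_\dd$, and by symmetry to its negative clusters.

In the limit, (a) gives $\nu_k(B(x,\rho))\lesssim\rho^{5/2}\log(1/\rho)$ for all $x$ and all small $\rho$. So the support of $\nu_k$ has Hausdorff dimension at least $5/2$. In particular it has positive diameter, and (b) shows that its upper box-counting dimension is at most $5/2$. This completes the proof of Theorem~\ref{main}.

\subsection{Some final comments}

By scaling, Theorem~\ref{main} holds on the torus of any side $L$. Fix $\lambda$ and $a$, and let
$$m_L=L^{-3}\Phi(1),\qquad M_L=L^{-3}\max_k\nu_k(1).$$
These are the magnetization and the mass of the largest cluster, per unit volume. The model has a phase transition \cite{FSS,CGW}, and the following shows that it is a percolation transition for the continuum clusters.

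\begin{corollary}\label{giant}
Along any sequence $L\to\infty$, $m_L\to0$ in probability if and only if $M_L\to0$ in probability.
\end{corollary}

\begin{proof}
As in \eqref{levy}, $P[M_L>t]\le2P[|m_L|>t]$. For the converse, we use the theorem of Hairer and Steele \cite{HS}: for a smooth compactly supported $\psi$ and small $c>0$, $E[\exp(c\,\Phi(\psi)^4)]$ is bounded uniformly in large $L$. Averaging over the translates of $\psi$, Jensen's inequality shows that $E[\exp(c\,m_L^4)]$ is bounded, for some $c>0$.

The variables $V_L=L^{-6}\sum_k\nu_k(1)^2$ have mean $E[m_L^2]$, so they are tight. Suppose that $M_L\to0$ and that $V_L\to V$ in law along a subsequence. By the central limit theorem for the signs, $m_L$ converges in law to $\sqrt V$ times an independent standard Gaussian variable. The bound on $E[\exp(c\,m_L^4)]$ forces $V=0$.
\end{proof}

We have proved convergence of the measures carried by the clusters. We have not proved that the clusters converge as sets for the Hausdorff distance, which would require excluding long pieces of clusters that carry no mass in the limit. We have also not constructed the clusters in infinite volume. At the critical value of $a$, one expects the measures $\nu_k$ to look like the free ones at small scales, and like the critical FK-Ising clusters of three-dimensional space at large scales. The second half of this picture remains a conjecture.

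\end{document}
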